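\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\bG}{\mathbf G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\sO}{\mathscr O}
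\newcommand{\hO}{\widehat{\mathscr O}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\text{-}\mathrm{la}}
\newcommand{\an}{\text{-}\mathrm{an}}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\GM}{\mathrm{GM}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}

\title[Locally analytic vectors and local shtukas]{Independence of locally analytic vectors for moduli of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dospinescu and Rodr\'iguez Camargo showed that the two $p$-adic groups acting on a basic local Shimura variety at infinite level have the same locally analytic vectors. We prove this for all basic moduli spaces of local shtukas, with any number of legs and arbitrary cocharacters, and for period sheaves along the whole of $\mathcal Y_{[0,\infty)}$, characteristic $p$ included. The radii of analyticity for the two groups agree up to a bounded factor, which is optimal. For local Shimura varieties we also prove the converse: independence holds only in the basic case. The underlying theorem on towers is proved for rigid spaces with arbitrary singularities.
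\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to extend a phenomenon discovered by Pan on the Lubin--Tate tower: two different $p$-adic Lie groups acting on one space can have the same locally analytic vectors.

Let $\bG$ be a connected reductive group over $\Q_p$, let $b\in\bG(\breve\Q_p)$, and let $\mu$ be a conjugacy class of cocharacters. The moduli space of local shtukas at infinite level $\cM_\infty$ classifies modifications $\cE_1\dashrightarrow\cE_b$ of $\bG$-bundles on the Fargues--Fontaine curve which are bounded by $\mu$. It carries commuting actions of $\bG(\Q_p)$ and of $\widetilde G_b=\underline{\mathrm{Aut}}(\cE_b)$, and two period maps to Schubert varieties in the $\B_{\mathrm{dR}}^+$-affine Grassmannian,
\[
\Gr_{\le\mu}\xleftarrow{\ \pi_\GM\ }\cM_\infty\xrightarrow{\ \pi_\HT\ }\Gr_{\le\mu^{-1}}.
\]
If $b$ is basic, then $\widetilde G_b=\bG_b(\Q_p)$ for an inner form $\bG_b$ of $\bG$.

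For the Lubin--Tate tower of $\mathrm{GL}_2(\Q_p)$, Pan \cite[Corollary 5.3.9]{Pan} proved that a function on $\cM_\infty$ is locally analytic for one group if and only if it is so for the other. Dospinescu and Rodr\'iguez Camargo \cite[Theorem 6.1.1]{DRC} extended this to all data with $b$ basic and $\mu$ minuscule, to derived locally analytic vectors, and to the period sheaves $\B_I$ with $I\subset(0,\infty)$. They deduce it from a theorem on towers over a smooth rigid space \cite[Theorem 3.0.1]{DRC}, whose proof uses toric charts and geometric Sen theory. Their results are used in the study of the locally analytic Jacquet--Langlands functor, see \cite{LSW,Xiao}. The analytic prismatization of \cite{ALRS} has since given a geometric explanation of locally analytic decompletion, again for smooth rigid spaces and with $p$ inverted.

If $\mu$ is not minuscule, the quotients of $\cM_\infty$ by compact open subgroups are only diamonds. They have no toric charts, and in general they are singular. This leads to the following question.

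\begin{question}
Do the two groups have the same locally analytic vectors for every $\mu$? How are the two radii of analyticity related? Is it necessary that $b$ be basic?
\end{question}

We answer the first two parts in general, and the third for local Shimura varieties. We begin with the general result on towers.

\subsubsection*{Cohomology of towers}
By a period sheaf $\B$ the reader may understand one of $\Q_p$, $\hO$, its tilt $\sO^\flat$, or $\B_I$ for a compact interval $I\subset[0,\infty)$ with rational ends; the last two are considered over a perfectoid base field. The general notion is Definition~\ref{def:period}. When $p$ is not invertible in $\B$, local analyticity is defined by Mahler expansions, as in \cite{BR,Porat,Hauck}.

Let $G$ be a uniform pro-$p$ group and put $G_n=G^{p^n}$. The locally analytic vectors of a Banach representation $V$ are the increasing union of subspaces $V^{G,r}$, $r\ge2$. Here $V^{G,r}$ consists of the vectors whose orbit map has Mahler coefficients $f_\alpha$ with $v(f_\alpha)-|\alpha|/r\to\infty$. Over $\Q_p$ this means, up to a bounded factor, analyticity on balls of radius $1/r$. There is a derived version, see \S\ref{ss:derived}.

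\begin{theorem}[Theorem~\ref{thm:towers} and Lemma~\ref{lem:rigid}]\label{intro:towers}
Let $X$ be any qcqs rigid space over a complete non-archimedean extension of $\Q_p$, with a continuous action of a compact $p$-adic Lie group $H$. Let $\widetilde X\to X$ be an $H$-equivariant pro\'etale torsor under a compact $p$-adic Lie group $G$, let $\B$ be a period sheaf, and put $N=R\Gamma_v(\widetilde X,\B)$. Then
\[
N^{R(G\times H)\la}\longrightarrow N^{RG\la}
\]
is an equivalence. If $G$ and $H$ are uniform, there is an integer $c$, depending only on the action of $H$ on $X$, such that
\[
H^i\big((N^{G,r})^{H,r'}\big)\xrightarrow{\ \sim\ }H^i(N^{G,r})\qquad\text{for all } r'\ge c(i+1)r .
\]
\end{theorem}

The same holds for every spatial diamond $X$ on which the action of $H$ \emph{admits flows} (Definition~\ref{def:flows}). This means that one-parameter subgroups of $H$ extend to actions of iterated extensions of closed discs, such as $\mathbb A_{\inf}/\xi^k$. The proof replaces Sen theory by a homotopy argument. The mod $p$ cohomology of a disc is very large, but its reduced part dies on a smaller disc. So a flow, run for a short time, acts trivially on cohomology. Moreover, lifting a flow by one step of the tower costs only one power of $p$. This gives an integral statement: for some constant $c_0$,
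\[
H_{n+c_0}\ \text{ acts trivially on }\ H^i(\widetilde X/G_n,\Fp)\ \text{ for all $i$ and $n$}
\]
(Proposition~\ref{prop:trivial}). Related results for a single space are Berkovich's continuity theorems \cite{Berk} and the crystallinity theorem of Hahn, Levy and Senger \cite{HLS}.

\subsubsection*{Locally analytic vectors of moduli of local shtukas}
We now allow $\cM_\infty$ to have any finite number of legs, each bounded by an arbitrary cocharacter, over an algebraically closed perfectoid field.

\begin{theorem}[Theorem~\ref{thm:shtukas}]\label{intro:shtukas}
Let $b$ be basic. Let $U\subset\cM_\infty$ be a quasi-compact open subspace, stable under compact open subgroups $K\subset\bG(\Q_p)$ and $\check K\subset\bG_b(\Q_p)$. For every period sheaf $\B$ there are natural equivalences
\[
R\Gamma_v(U,\B)^{RK\la}\xleftarrow{\ \sim\ }R\Gamma_v(U,\B)^{R(K\times\check K)\la}\xrightarrow{\ \sim\ }R\Gamma_v(U,\B)^{R\check K\la}.
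\]
If $K$ and $\check K$ are uniform, there is an integer $c$ such that, for all $r$,
\[
\B(U)^{K,r}\subset\B(U)^{\check K,cr}\qquad\text{and}\qquad\B(U)^{\check K,r}\subset\B(U)^{K,cr}.
\]
\end{theorem}

In particular, every $K_n$-analytic function on $U$ is $\check K_{n+c'}$-analytic, and conversely, with $c'$ independent of $n$. The linear dependence on $r$ cannot be improved (Remark~\ref{rem:optimal}). Radii of analyticity at finite levels of the Lubin--Tate tower were studied by Lo \cite{Lo} and Sheth \cite{Sheth}; we know of no earlier comparison of the two radii. As in \cite{DRC}, it follows that the local pieces of the associated Jacquet--Langlands functors commute with passage to locally analytic vectors (Corollary~\ref{cor:JL}).

\subsubsection*{The non-basic case}
For arbitrary $b$ and $\mu$ one half of Theorem~\ref{intro:shtukas} survives: the $K$-locally analytic vectors are locally analytic for every $p$-adic Lie subgroup of $\widetilde G_b$. For local Shimura varieties the other half characterizes basic elements.

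\begin{theorem}[Theorem~\ref{thm:converse}]\label{intro:converse}
Let $\cM_\infty$ be a local Shimura variety at infinite level, and let $H$ be a compact $p$-adic Lie group acting through $\widetilde G_b$. Let $U\subset\cM_\infty$ be a non-empty quasi-compact open subspace, stable under $K\times H$, which $\pi_\HT$ maps into an affine open subset of the flag variety. If $R\Gamma_v(U,\hO)^{RH\la}$ is $K$-locally analytic, then $b$ is basic.
\end{theorem}

The proof uses that the target of $\pi_\HT$ is a rigid space. We do not decide when the other half holds if $b$ is non-basic and $\mu$ is non-minuscule.

\subsection*{Outline of the paper}
Section~\ref{s:prelim} introduces period sheaves and analytic vectors, and proves a quantitative criterion for analyticity. Section~\ref{s:flows} contains the homotopy argument. The two are combined in Section~\ref{s:towers} and applied to shtukas in Section~\ref{s:shtukas}.

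\subsection*{Conventions}
We work on the $v$-site of \cite{ECD} over a fixed spatial diamond $S$, usually the diamond of a field. Products are taken over $S$, cohomology is $v$-cohomology, and set-theoretic cutoffs are suppressed. An action of a profinite group $H$ is a left action of the sheaf $\underline H$ over $S$. On an $H$-equivariant $G$-torsor the two actions commute. The $v$-cohomology of a qcqs space commutes with filtered colimits of sheaves, and we use this without comment.

\section{Preliminaries}\label{s:prelim}

In this section we fix the coefficients, and describe derived analytic vectors by explicit complexes of Banach modules. We then prove the analyticity criterion, Proposition~\ref{prop:criterion}.

\subsection{Lattices and period sheaves}
A \emph{lattice} is an abelian group $E$ with an injective endomorphism $\pi$, such that $E$ is $\pi$-adically complete and $pE\subset\pi E$. Then $E[1/\pi]$ is a Banach module over the Tate ring $\Z(\!(\pi)\!)$.

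Let $\sO^\flat\supset\sO^{\flat+}\supset\sO^{\flat\circ\circ}$ be the structure sheaf on perfectoid spaces of characteristic $p$, and its subsheaves of integral and of topologically nilpotent sections. Let $T$ be affinoid perfectoid with pseudo-uniformizer $\varpi$. On $T$ the sheaf $\sO^\flat$ is acyclic and $\sO^{\flat+}$ is almost acyclic \cite[Proposition 8.8]{ECD}. Hence $\sO^{\flat\circ\circ}=\bigcup_n\varpi^{1/p^n}\sO^{\flat+}$ and $\sO^{\flat\circ\circ}/\varpi$ are acyclic. If $T$ is strictly totally disconnected, $\Fp$ is acyclic too.

\begin{definition}\label{def:period}
Let $Y$ be a small $v$-stack over $S$. An abelian sheaf on $Y_v$ is \emph{elementary} if its restriction to every strictly totally disconnected $T\to Y$ is a direct sum of sheaves of the form $\Fp$ or $\sO^{\flat\circ\circ}/\varpi$. A \emph{lattice sheaf} is an abelian sheaf $\cL$ with an injective endomorphism $\pi$, such that $\cL=\varprojlim_l\cL/\pi^l$ and $\cL/\pi$ is elementary. A \emph{period sheaf} is a sheaf $\B=\B^\circ[1/\pi]$, where $\B^\circ$ is a given lattice sheaf on $S$.
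\end{definition}

Let $T\to Y$ be strictly totally disconnected and let $\Sigma$ be a profinite set. By d\'evissage, a lattice sheaf $\cL$ is acyclic on $T$, the group $\cL(T)$ is a lattice, and
\begin{equation}\label{eq:lattice}
\cL(T)/\pi=(\cL/\pi)(T),\qquad \cL(T\times\underline\Sigma)=C(\Sigma,\cL(T)),
\end{equation}
where $C$ denotes continuous functions.

\begin{example}
The pairs $(\Z_p,p)$, $(\hO^{\circ\circ},p)$ and $(\sO^{\flat\circ\circ},\varpi)$ give the period sheaves $\Q_p$, $\hO$ and $\sO^\flat$. The second is attached to any map $S\to\Spd\Q_p$, and the third to a pseudo-uniformizer $\varpi$ on $S$.

Given such a $\varpi$, let $I=[s_0,s_1]\subset[0,\infty)$ have rational ends, with $s_1>0$. The sheaves $\B_I\supset\B_I^+$ are the functions on the rational subset $\{|p|^{s_1}\le|[\varpi]|\le|p|^{s_0}\}$ of $\mathcal Y_{[0,\infty)}$. By \cite[Theorem 2.2.4]{DRC}, once the relevant roots of $\varpi$ exist, $\B_I^+/[\varpi^{1/s_1}]$ equals
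\[
(\sO^{\flat+}/\varpi^{1/s_1})[t]\ \text{ if }s_0=0,\qquad(\sO^{\flat+}/\varpi^{1/s_1})[t,t']/(tt'-\varpi^{1/s_0-1/s_1})\ \text{ if }s_0>0 .
\]
Both are free over $\sO^{\flat+}/\varpi^{1/s_1}$. So $\B_I$ is a period sheaf, with $\B^\circ=\bigcup_n[\varpi^{1/p^n}]\B_I^+$ and $\pi=[\varpi^{1/p^k}]$ for any $k$ with $p^k\ge s_1$.
\end{example}

\subsection{Analytic vectors}
Let $G$ be a uniform pro-$p$ group with ordered basis $g_1,\dots,g_d$, which gives coordinates $x\in\Z_p^d$ on $G$. Let $\fm$ be the maximal ideal of $\Z_p[\![G]\!]$, and put $\delta^\alpha=\prod_i(g_i-1)^{\alpha_i}$. Recall from \cite[Chapter 7]{DDMS} that
\[
\fm^k=\Big\{\sum_\alpha c_\alpha\delta^\alpha:\ c_\alpha\in\Z_p,\ v_p(c_\alpha)\ge k-|\alpha|\Big\},
\]
and that the graded ring of $\Fp[\![G]\!]$ for its maximal ideal is a polynomial ring.

Let $V^\circ$ be a lattice with a continuous action of $G$ commuting with $\pi$, and let $V=V^\circ[1/\pi]$. For an integer $r\ge2$ we put
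\[
V^{G,r}=\{y\in V:\ \pi^{-l}\fm^{rl}y\to0\text{ as }l\to\infty\}.
\]
This is a Banach module, whose lattice consists of the $y\in V^{G,r}$ with $\fm^{rl}y\subset\pi^lV^\circ$ for all $l\ge0$.

The main example is $V^\circ=C(G,E)$, for a lattice $E$, with $G$ acting by right translation. We then denote the lattice of $V^{G,r}$ by $C^r(G,E)$. Every $f\in C(G,E)$ can be paired with measures, and has a Mahler expansion $f=\sum_\alpha\binom x\alpha f_\alpha$ with $f_\alpha=\langle\delta^\alpha,f\rangle$. Since $\fm^k$ is a two-sided ideal,
\begin{equation}\label{eq:mahler}
\fm^kf\subset\pi^lC(G,E)\iff\langle\fm^k,f\rangle\subset\pi^lE\iff p^{\max(0,k-|\alpha|)}f_\alpha\in\pi^lE\ \text{ for all }\alpha .
\end{equation}

\begin{lemma}\label{lem:Cr}
We have $C^r(G,E)=\widehat\bigoplus_\alpha\,\pi^{\lfloor|\alpha|/r\rfloor}\binom x\alpha E$. If $p^n\ge r$, then left translation by $G_n$ is trivial on $C^r(G,E)/\pi$.
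\end{lemma}

\begin{proof}
Put $l_\alpha=\lfloor|\alpha|/r\rfloor$. The exponent $\max(0,rl-|\alpha|)$ vanishes for $l\le l_\alpha$, and is at least $2(l-l_\alpha)-1$ for $l>l_\alpha$. As $pE\subset\pi E$, we see from \eqref{eq:mahler} that $f\in C^r(G,E)$ if and only if the elements $\pi^{-l_\alpha}f_\alpha$ lie in $E$ and tend to $0$.

The left translate $f'$ of $f$ by a measure $\nu$ satisfies $\langle\lambda,f'\rangle=\langle\nu\lambda,f\rangle$. By \eqref{eq:mahler}, left translation by $\fm^r$ maps $C^r(G,E)$ into $\pi C^r(G,E)$, and so does $p$. Finally, any $g\in G_n$ is a $p^n$-th power, so $g-1\in\fm^{p^n}+p\Z_p[\![G]\!]$.
\end{proof}

Applying the lemma to orbit maps shows that $\bigcup_rV^{G,r}$ is the space $V^{G\la}$ of locally analytic vectors. If $\pi=p$ and $n\ge1$, Amice's theorem \cite{Amice} gives more precisely
\begin{equation}\label{eq:amice}
V^{G,\,p^n(p-1)}\subset V^{G_n\an}\subset V^{G,\,p^{n+1}}.
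\end{equation}

\subsection{Derived analytic vectors}\label{ss:derived}
Let $X$ be a spatial diamond with an action of $H$, and let $\widetilde X\to X$ be an $H$-equivariant $G$-torsor, with $G$ and $H$ uniform. Choose a $v$-hypercover $T_\bullet\to[X/\underline H]$ by strictly totally disconnected spaces, and let $\widetilde T_\bullet$ be its pullback to $\widetilde X$. Each torsor $\widetilde T_k\to T_k$ is trivial. So $N=R\Gamma_v(\widetilde X,\B)$ is represented by the complex $N^\bullet=\B(\widetilde T_\bullet)$, and by \eqref{eq:lattice}
\[
N^k\cong C(G\times H,\B^\circ(T_k))[1/\pi].
\]

Derived locally analytic vectors are the group cohomology of the tensor product with locally analytic functions on the group \cite{RJRC,Porat}. The terms $N^k$ are induced from the trivial subgroup, so they have no higher locally analytic vectors for $G$, $H$ or $G\times H$. We therefore define $N^{G,r}$ and $(N^{G,r})^{H,r'}$ termwise. By Lemma~\ref{lem:Cr} these complexes compute the cohomology of lattice sheaves on $X$ and on $[X/\underline H]$, with $\pi$ inverted, so they do not depend on $T_\bullet$. We have
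\begin{equation}\label{eq:colim}
N^{RG\la}=\varinjlim_rN^{G,r},\qquad N^{R(G\times H)\la}=\varinjlim_{r,r'}\,(N^{G,r})^{H,r'}.
\end{equation}
For general compact $p$-adic Lie groups one first passes to uniform open subgroups, which does not change locally analytic vectors.

By the open mapping theorem, a complex of Banach modules which is exact in some degree is exact in that degree as a complex of solid modules. So the equivalences below hold for solid representations, as in \cite{DRC}.

\subsection{A criterion for analyticity}
The next result plays the role of \cite[Proposition 2.3.5]{DRC}. It controls the radius, and its hypothesis involves only cohomology groups.

\begin{proposition}\label{prop:criterion}
Let $H$ be uniform and let $\fm\subset\Z_p[\![H]\!]$ be the maximal ideal. Let $M$ be a complex of lattices with $H$-action, in degrees $\ge0$, with terms of the form $M^j\cong C(H,E^j)$. Suppose that $\fm^s$ kills all $H^j(M/\pi)$. If $r>(i+1)s+1$, then
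\[
H^i\big(M[1/\pi]^{H,r}\big)\longrightarrow H^i(M[1/\pi])
\]
is bijective.
\end{proposition}

\begin{proof}
Let $\Omega=\Fp[\![H]\!]$, with maximal ideal $J$. Put $\overline M=M/\pi$ and $e=(i+1)s$.

\emph{Step 1. If an $\Omega$-module $Q$ is killed by $J^s$, then $\Ext^a_\Omega(J^k,Q)\to\Ext^a_\Omega(J^{k+s},Q)$ is zero for all $a,k\ge0$.} By d\'evissage we may assume $s=1$. Then $\Ext^a_\Omega(-,Q)=\Hom_{\Fp}(\Tor_a^\Omega(\Fp,-),Q)$. Lift the Koszul resolution of $\Fp$ over $\mathrm{gr}\,\Omega$ to a strictly exact filtered resolution $P_\bullet$ by finite free right $\Omega$-modules \cite[V.2.1.1]{Lazard}; the generators of $P_a$ have filtration degree $a$. By strictness, every cycle in $P_aJ^{k+1}$ is the boundary of an element of $P_{a+1}J^k$. Thus $\Tor_a^\Omega(\Fp,J^{k+1})\to\Tor_a^\Omega(\Fp,J^k)$ is zero.

\emph{Step 2. Let $j\le i$ and $\bar x\in\overline M{}^j$. If $J^kd\bar x=0$, then $\bar x\in\overline M{}^j[J^{k+e}]+d\overline M{}^{j-1}$.} Each term of $\overline M$ is a direct sum of copies of the Pontryagin dual of the noetherian ring $\Omega$, and so is injective. Therefore
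\[
\overline M/\overline M[J^k]=\Hom_\Omega(J^k,\overline M)=R\Hom_\Omega(J^k,\overline M).
\]
The $j$-th cohomology group of this complex has a filtration, functorial in $k$, whose $j+1$ graded pieces are subquotients of $\Ext^a_\Omega(J^k,H^{j-a}(\overline M))$. By Step 1, passing from $k$ to $k+s$ kills the graded pieces. So passing from $k$ to $k+e$ kills the whole group, which is the claim.

\emph{Step 3.} Let $M'=M\cap M[1/\pi]^{H,r}$. An element $y\in M$ lies in $M'$ if and only if there are integers $k_l\ge0$ with
\begin{equation}\label{eq:kl}
\fm^{k_l}y\subset\pi^{l+1}M\quad(l\ge0),\qquad k_l-rl\to-\infty .
\end{equation}
It suffices to show that $H^j(M/M')=0$ for $j\le i$. Let $x\in M^j$ with $dx\in M'$, and choose $(k_l)$ as in \eqref{eq:kl} for $dx$. Replace $k_l$ by $\max_{l'\le l}\big(k_{l'}+(e+1)(l-l')\big)$. As $r>e+1$, this preserves \eqref{eq:kl}, and now $k_{l+1}\ge k_l+e+1$.

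Starting with $x_0=x$, we construct decompositions
\[
x_l=z_l+dy_l+\pi x_{l+1}
\]
in $M$, in which the Mahler coefficients of $z_l$ vanish for $|\alpha|\ge k_l+e$. By \eqref{eq:mahler}, such a $z_l$ satisfies $\fm^{k_l+e+t}z_l\subset\pi^{t+1}M$ for all $t\ge0$. Suppose that the decompositions have been found for $l'<l$. Since $k_l\ge k_{l'}+e+(l-l')$, we have $\fm^{k_l}\pi^{l'}z_{l'}\subset\pi^{l+1}M$. From
\[
\pi^ldx_l=dx-\sum_{l'<l}\pi^{l'}dz_{l'}
\]
we get $J^{k_l}d\bar x_l=0$. By Step 2 we can write $\bar x_l=\bar z_l+d\bar y_l$ with $J^{k_l+e}\bar z_l=0$. By \eqref{eq:mahler}, the Mahler coefficients of $\bar z_l$ vanish for $|\alpha|\ge k_l+e$. Lifting the other coefficients, and $\bar y_l$, gives the next decomposition.

Put $z=\sum_l\pi^lz_l$ and $y=\sum_l\pi^ly_l$. Then $x=z+dy$, and the estimates above give $\fm^{k_l+e}z\subset\pi^{l+1}M$ for all $l$. Hence $z\in M'$.
\end{proof}

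\section{Flows and mod $p$ cohomology}\label{s:flows}

This section contains the geometric part of the argument. Its goal is Proposition~\ref{prop:trivial}, which provides the hypothesis of the criterion above.

\subsection{Balls}
A map $S\to\Spd\Q_p$ gives an untilt $T^\sharp$ of every perfectoid space $T$ over $S$. The associated \emph{disc} is the sheaf $\D\colon T\mapsto\sO^+(T^\sharp)$, which is the diamond of the closed unit disc.

\begin{definition}
A \emph{ball} of length $d$ is a sheaf $W$ of $\underline{\Z_p}$-modules on $S$ having a filtration with $d$ graded pieces, each of which is a disc. The discs may belong to different maps $S\to\Spd\Q_p$.
\end{definition}

A ball is an iterated torsor under discs, hence a spatial diamond \cite[Proposition 13.4]{ECD}. Multiplication by $p^j$ is an isomorphism $W\cong p^jW$, and $\bigcap_jp^jW=0$. Idempotents in a Tate algebra $A\langle x\rangle$ lie in $A$. By induction on $d$, it follows that
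\begin{equation}\label{eq:connected}
H^0(W\times Y,\Fp)=H^0(Y,\Fp)
\end{equation}
for every small $v$-sheaf $Y$. In particular, two sections of a finite \'etale cover of $W\times Y$ which agree on $0\times Y$ are equal.

The next lemma is a Poincar\'e lemma for the $q$-difference complex of a torus, the complex familiar from \cite{BMS}.

\begin{lemma}\label{lem:disc}
There is an integer $a_0$, depending only on $p$, with the following property. Let $T$ be strictly totally disconnected and let $\cF$ be an elementary sheaf on $T$. Then
\[
\widetilde H^j(\cF)=\ker\big(H^j(\D\times T,\cF)\to H^j(0\times T,\cF)\big)
\]
vanishes for $j>2$, and pullback along $p^{a_0}\colon\D\to\D$ kills it for all $j$.
\end{lemma}

\begin{proof}
We first treat $\cF=\sO^{\flat\circ\circ}/\varpi$, together with the auxiliary sheaf $\cF=\sO^\flat$. Write $T=\Spa(A,A^+)$. The untilt $T^\sharp$ admits a map to $\Spa\Q_p^{\mathrm{cyc}}$, which gives $\varepsilon=(1,\zeta_p,\dots)\in A^+$, and $\varepsilon-1$ is a pseudo-uniformizer. The torus $\mathbb T=\{|1+x|=1\}\subset\D\times T$ has the affinoid perfectoid cover
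\[
\widetilde{\mathbb T}=\Spa\big(A\langle z^{\pm1/p^\infty}\rangle,A^+\langle z^{\pm1/p^\infty}\rangle\big),\qquad z^\sharp=1+x .
\]
It is a torsor under $\Gamma=\gamma^{\Z_p}$, where $\gamma z^s=\varepsilon^sz^s$. So the cohomology of a rational subset of $\mathbb T$ is computed by $\gamma-1$ acting on the sections over its preimage. Applied to $p\D\times T\cong\D\times T$, this gives vanishing for $j>1$.

For $m=0,1$ consider the rational subset
\[
\widetilde V_m=\{|z-1|\le|\varepsilon-1|^{p^m}\}\subset\widetilde{\mathbb T}.
\]
It is stable under $\Gamma^{p^m}$ and disjoint from its other translates. Thus $V_1=\widetilde V_1/\Gamma^p$ and $V_0=\widetilde V_0/\Gamma$ are open neighbourhoods of the zero section, with $V_1\subset V_0\subset\mathbb T$. They are defined over $\Q_p^{\mathrm{cyc}}$, so $V_1$ contains $p^{a_1}\D\times T$ for some $a_1$ depending only on $p$.

Let $s=up^k$, with $k\in\Z$ and $u$ an integer prime to $p$. On $\widetilde V_0$ we have
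\[
|z^s-1|=|z-1|^{p^k}\le|\varepsilon-1|^{p^k}=|\varepsilon^s-1| .
\]
So there is a continuous $A^+$-linear map $\sigma\colon\sO^{\flat+}(\widetilde{\mathbb T})\to\sO^{\flat+}(\widetilde V_0)$ given by
\[
\sigma(1)=0,\qquad\sigma(z^s)=\frac{z^s-1}{\varepsilon^s-1}\quad(s\ne0).
\]
It induces a map $\cF(\widetilde{\mathbb T})\to\cF(\widetilde V_0)$. For $f=\sum_sf_sz^s$ one checks on monomials that
\[
\sigma((\gamma-1)f)=f-f(1),\qquad(\gamma-1)\sigma(f)=f-f_0 .
\]
By the first identity, every class in $H^0(\mathbb T,\cF)$ becomes constant on $V_0$. By the second, every class in $H^1(\mathbb T,\cF)$ is represented on $V_0$ by a constant cocycle $\gamma\mapsto f_0$. Its restriction to $V_1$ is the cocycle $\gamma^p\mapsto pf_0=0$. Hence pullback along $p^{a_1}$ kills $\widetilde H^j(\cF)$ for all $j$.

The functors $\widetilde H^j$ are direct summands of cohomology, so they have long exact sequences. The Artin--Schreier sequence $0\to\Fp\to\sO^\flat\to\sO^\flat\to0$ now gives the lemma for $\Fp$, with $a_0=2a_1$. The general case follows by taking direct sums.
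\end{proof}

\begin{proposition}\label{prop:ball}
Let $W$ be a ball of length $d$ and put $a=3a_0d$. Let $Y$ be a small $v$-sheaf and $\cF$ an elementary sheaf on $Y$. Then the restriction to $p^aW\times Y$ of any class in $H^i(W\times Y,\cF)$ is the pullback of its restriction to $0\times Y$.
\end{proposition}

\begin{proof}
We must show that pullback along $p^a\colon W\to W$ maps $H^i(W\times Y,\cF)$ into $H^i(Y,\cF)$. We use induction on $d$. Choose an exact sequence $0\to\D\to W\to W'\to0$ with $W'$ of length $d-1$. Let $q\colon W\times Y\to W'\times Y$ be the projection, and let $\mathcal K$ be the cone of $\cF\to Rq_*\cF$. Multiplication by $p^{a_0}$ on $W$ and $W'$, which we denote by $\psi$, induces a map $\psi^*\mathcal K\to\mathcal K$.

Locally, a section of $W'$ lifts to a section $w$ of $W$. The map induced by $\psi$ on the fibres of $q$ is then $w+x\mapsto p^{a_0}w+p^{a_0}x$, for $x\in\D$. By Lemma~\ref{lem:disc}, the cohomology sheaves of $\mathcal K$ lie in degrees $0,1,2$, and $\psi^*\mathcal K\to\mathcal K$ is zero on them. Hence $(\psi^*)^3=0$ on $H^i(W'\times Y,\mathcal K)$. So $(\psi^*)^3$ maps $H^i(W\times Y,\cF)$ into $q^*H^i(W'\times Y,\cF)$, and the induction hypothesis applies.
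\end{proof}

\subsection{Actions admitting flows}

\begin{definition}\label{def:flows}
An action of a compact $p$-adic Lie group $H$ on a $v$-sheaf $X$ \emph{admits flows} if the following holds for every continuous homomorphism $\rho\colon\Z_p\to H$. There are an integer $j\ge0$, a ball $W$ acting on $X$, and a section $w_0\in W(S)$, such that $\rho(p^jt)\cdot x=(tw_0)\cdot x$ as maps $\underline{\Z_p}\times X\to X$.
\end{definition}

For rigid spaces, flows are provided by the $p$-adic interpolation of iterates due to Bell and Poonen \cite{Bell,Poonen}. We recall the argument.

\begin{lemma}\label{lem:rigid}
Let $X$ be a qcqs rigid space over a complete non-archimedean extension $L$ of $\Q_p$, and let $S=\Spd L$. Every continuous action of a compact $p$-adic Lie group on $X$ admits flows.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many affinoids, and cover their pairwise intersections by finitely many affinoids. An open subgroup stabilizes each of these affinoids $\Spa(A,A^\circ)$ and acts continuously on $A$ \cite[\S2]{SchLT}. Choose a ring of definition $A_0\subset A$ which is topologically of finite type over $\mathcal O_L$. For large $j$, the element $h=\rho(p^j)$ satisfies $(h-1)A_0\subset p^2A_0$ for all these $A$, since this can be checked on finitely many generators. Then
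\[
f\longmapsto\sum_{k\ge0}\binom wk(h-1)^kf
\]
is a continuous linear map $A\to A\langle w\rangle$ which specializes to $h^n$ at $w=n\in\mathbb N$. A Tate series which vanishes at all points with coordinates in $\mathbb N$ is zero. So this map is a ring homomorphism and defines an action of $\D$, whose restriction to $\underline{\Z_p}$ is $t\mapsto h^t$. The formula commutes with the restriction maps, so these actions glue. Take $W=\D$ and $w_0=1$.
\end{proof}

\begin{lemma}\label{lem:etale}
Let $q\colon X\to Z$ be an $H$-equivariant separated \'etale map, with $X$ a spatial diamond. If the action on $Z$ admits flows, so does the action on $X$.
\end{lemma}

\begin{proof}
Let $(Y_k)$ be a cofiltered system of spatial diamonds over $Z$. By \cite[Proposition 11.23]{ECD},
\[
\Hom_Z(\varprojlim Y_k,X)=\varinjlim\Hom_Z(Y_k,X).
\]
Given $\rho$, let $(j,W,w_0)$ be as in Definition~\ref{def:flows} for $Z$. Take $Y_k=p^kW\times X$, mapping to $Z$ by $(w,x)\mapsto w\cdot q(x)$. The limit is $X$. So for large $k$ the identity of $X$ extends to a map $\phi\colon p^kW\times X\to X$ over $Z$. Now apply the same formula to the systems $p^kW\times p^kW\times X$ and $\underline{p^k\Z_p}\times X$. After increasing $k$, it shows that $\phi$ is an action, and that $\phi(tw_0,x)=\rho(p^jt)\cdot x$ for $t\in\underline{p^k\Z_p}$. So $(j+k,p^kW,p^kw_0)$ works for $X$.
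\end{proof}

\subsection{Lifting flows to a tower}
The previous lemma gives no control on $k$. In a $p$-adic Lie tower, a norm construction shows that each step costs one power of $p$.

\begin{lemma}\label{lem:lift}
Let a ball $W$ act on a small $v$-sheaf $X$, and let $a$ be as in Proposition~\ref{prop:ball}. Let $\widetilde X\to X$ be a torsor under a uniform group $G$, and put $X_n=\widetilde X/G_n$. Let $h$ be an automorphism of $\widetilde X$ which commutes with $G$ and acts on $X$ as $w_0\in W(S)$. Then for every $n\ge0$ the action of $p^{n+a}W$ lifts to an action on $X_n$ which commutes with $G$, and in which $p^{n+a}w_0$ acts as $h^{p^{n+a}}$.
\end{lemma}

\begin{proof}
We write $X_{n,x}$ for the fibre over a section $x$ of $X$. We construct isomorphisms of $G/G_n$-torsors over $p^{n+a}W\times X$,
\[
s_n(w,x)\colon X_{n,x}\xrightarrow{\sim}X_{n,w\cdot x},\qquad s_n(0,x)=\mathrm{id},\quad s_n(p^{n+a}w_0,x)=h^{p^{n+a}}.
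\]
By \eqref{eq:connected}, such an $s_n$ is automatically an action. The case $n=0$ is trivial. Suppose that $s_n$ is given, and put $j=n+a$.

The group $A=G_n/G_{n+1}$ is central in $G/G_{n+1}$ and is killed by $p$. So the isomorphisms of torsors $X_{n+1,x}\to X_{n+1,w\cdot x}$ which lift $s_n(w,x)$ form an $A$-torsor $P(w,x)$ over $Y=p^jW\times X$. Apply Proposition~\ref{prop:ball}, with $i=1$, to the $A$-torsor $(v,w,x)\mapsto P(w,v\cdot x)$ over $W\times Y$. We obtain an isomorphism of $A$-torsors over $p^aW\times Y$,
\[
\iota_v\colon P(w,x)\xrightarrow{\sim}P(w,v\cdot x),
\]
which we normalize by $\iota_0=\mathrm{id}$. Since $p^jW\subset p^aW$, we can define, for a local section $u$ of $P(w,x)$,
\[
\mathrm{Nm}(u)=\iota_{(p-1)w}(u)\circ\dots\circ\iota_w(u)\circ u\colon\ X_{n+1,x}\longrightarrow X_{n+1,(pw)\cdot x}.
\]
Multiplying $u$ by $\alpha\in A$ multiplies $\mathrm{Nm}(u)$ by $\alpha^p=1$. Thus $\mathrm{Nm}(u)$ does not depend on $u$, and it descends to $Y$. As $p\colon p^jW\to p^{j+1}W$ is an isomorphism, we may put $s_{n+1}(pw,x)=\mathrm{Nm}(u)$.

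For $w=0$ we can take $u=\mathrm{id}$, so $s_{n+1}(0,x)=\mathrm{id}$. For $w=p^jw_0$, the map $h^{p^j}$ is a section $u_x$ of $P(w,x)$ defined on all of $X$. The sections $\iota_v(u_x)$ and $u_{v\cdot x}$ agree for $v=0$, hence on $p^aW\times X$ by \eqref{eq:connected}. Therefore $\mathrm{Nm}(u_x)=h^{p^{j+1}}$.
\end{proof}

\begin{proposition}\label{prop:trivial}
Let $H$ be a uniform group whose action on $X$ admits flows. There is an integer $c_0\ge0$ with the following property. Let $\widetilde X\to X$ be any $H$-equivariant torsor under a uniform group $G$. Let $\cF_0$ be an elementary sheaf on $S$ with an action of $G/G_n$, and let $\cF$ be its twist by $X_n\to X$. Then $H_{n+c_0}$ acts trivially on $H^i(X,\cF)$ for all $i$.
\end{proposition}

\begin{proof}
Let $h_1,\dots,h_d$ be an ordered basis of $H$. The representation $H^i(X,\cF)$ is smooth, as one sees by computing it with a hypercover of $[X/\underline H]$ as in \S\ref{ss:derived}. So it suffices to treat the elements $h_k^{p^{n+c_0}}$. Fix $k$. For some $j$, the element $h=h_k^{p^j}$ acts on $X$ as a section $w_0$ of a ball $W$ acting on $X$.

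Let $W'=p^{n+a}W$, and let $\phi,\mathrm{pr}\colon W'\times X\to X$ be the action and the projection. Lemma~\ref{lem:lift} gives an isomorphism $\phi^*\cF\cong\mathrm{pr}^*\cF$. A section $w\in W'(S)$ is an automorphism of the pair $(X,X_n)$, and it acts on cohomology by
\[
H^i(X,\cF)\xrightarrow{\phi^*}H^i(W'\times X,\phi^*\cF)\cong H^i(W'\times X,\mathrm{pr}^*\cF)\xrightarrow{w^*}H^i(X,\cF).
\]
The sheaf $\cF$ is elementary. So Proposition~\ref{prop:ball} shows that $w^*=0^*$ for $w\in p^aW'(S)$, and such a $w$ acts trivially. This applies to $w=p^{n+2a}w_0$, which acts on $X_n$ as $h_k^{p^{n+j+2a}}$. We take for $c_0$ the maximum of $j+2a$ over all $k$.
\end{proof}

Taking $\cF_0=\Fp[G/G_n]$ gives the statement about $H^i(X_n,\Fp)$ made in the introduction.

\section{Locally analytic vectors of towers of diamonds}\label{s:towers}

We can now prove the general theorem. By Lemma~\ref{lem:rigid} it contains Theorem~\ref{intro:towers}.

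\begin{theorem}\label{thm:towers}
Let $G$ and $H$ be compact $p$-adic Lie groups. Let $X$ be a spatial diamond with an action of $H$ which admits flows, and let $\widetilde X\to X$ be an $H$-equivariant pro\'etale $G$-torsor. Let $\B$ be a period sheaf and put $N=R\Gamma_v(\widetilde X,\B)$.
\begin{enumerate}
\item Suppose that $G$ and $H$ are uniform. There is an integer $c$, depending only on the action of $H$ on $X$, such that
\[
H^i\big((N^{G,r})^{H,r'}\big)\longrightarrow H^i(N^{G,r})
\]
is bijective for all $i\ge0$, $r\ge2$ and $r'\ge c(i+1)r$. In particular $\B(\widetilde X)^{G,r}\subset\B(\widetilde X)^{H,cr}$.
\item The map $N^{R(G\times H)\la}\to N^{RG\la}$ is an equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Choose $n$ with $r\le p^n<pr$. Let $\mathcal C_r$ be the sheaf on $S$ whose value on a strictly totally disconnected $T$ is
\[
C^r(G,\B^\circ(T))\subset\B^\circ(T\times\underline G).
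\]
By Lemma~\ref{lem:Cr} it is a completed direct sum of copies of $\B^\circ$, hence a lattice sheaf. It is defined by conditions on right translations, so $\underline G$ acts on it by left translation. Each element of $G_n$ acts trivially on $\mathcal C_r/\pi$, by the same lemma. By \eqref{eq:lattice}, sections of $\mathcal C_r/\pi$ over $T\times\underline{G_n}$ are locally constant functions on $G_n$. So the sheaf $\underline{G_n}$ acts trivially on $\mathcal C_r/\pi$ as well.

Let $\cL_r$ be the lattice sheaf on $[X/\underline H]$ obtained by twisting $\mathcal C_r$ with the $G$-torsor $[\widetilde X/\underline H]$. Let $T_\bullet$ be as in \S\ref{ss:derived}, let $T'_\bullet$ be its pullback to $X$, and put $M=\cL_r(T'_\bullet)$. By construction $M[1/\pi]=N^{G,r}$. Since $T'_k\cong T_k\times\underline H$, the identities \eqref{eq:lattice} give
\[
M^k\cong C(H,\cL_r(T_k)),\qquad H^j(M/\pi)=H^j(X,\cL_r/\pi).
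\]

On $X$, the sheaf $\cL_r/\pi$ is the twist of $\mathcal C_r/\pi$ by $X_n$. By Proposition~\ref{prop:trivial}, the group $H_{n+c_0}$ acts trivially on all $H^j(M/\pi)$. These are $\Fp$-vector spaces, so they are killed by $(h_k-1)^{p^{n+c_0}}$, where $h_1,\dots,h_d$ is an ordered basis of $H$. Hence they are killed by $\fm^s$, with
\[
s=d\,p^{n+c_0}\le d\,p^{c_0+1}r .
\]
Proposition~\ref{prop:criterion} gives the claim, with $c=d\,p^{c_0+1}+1$. The last assertion is the case $i=0$.

(2) We may replace $G$ and $H$ by uniform open subgroups. This replaces $X$ by a finite \'etale cover, on which the action still admits flows by Lemma~\ref{lem:etale}. Now pass to the colimit in (1), first over $r'$ and then over $r$, and use \eqref{eq:colim}.
\end{proof}

\section{Locally analytic vectors of moduli of local shtukas}\label{s:shtukas}

In this section we verify that Theorem~\ref{thm:towers} applies to Schubert varieties, and we prove Theorems~\ref{intro:shtukas} and~\ref{intro:converse}.

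\subsection{The setup}
Let $C$ be an algebraically closed perfectoid field over $\overline{\mathbb F}_p$ and let $S=\Spa(C,\mathcal O_C)$. Let $C_1,\dots,C_m$ be untilts of $C$ of characteristic $0$ which define distinct points of the Fargues--Fontaine curve. Let $\xi_i\in A_{\inf}=W(\mathcal O_C)$ generate the kernel of $A_{\inf}\to\mathcal O_{C_i}$. Fix a connected reductive group $\bG$ over $\Q_p$, an element $b\in\bG(\breve\Q_p)$, and arbitrary conjugacy classes $\mu_i$ of cocharacters of $\bG_{C_i}$.

Let $\cM_\infty$ be the sheaf over $S$ of modifications $\cE_1\dashrightarrow\cE_b$ at these points, bounded by $\mu_i$ at the $i$-th point. Put $\Gr_{\le\mu}=\prod_i\Gr_{\bG,\le\mu_i,C_i}$, and define $\Gr_{\le\mu^{-1}}$ in the same way. We need the following facts.
\begin{enumerate}
\item[(a)] The sheaf $\Gr_{\le\mu}$ is a spatial diamond, proper over $S$ \cite[\S19.2]{SW}. For $k$ large, the action of $\prod_i\bG(\B^+_{\mathrm{dR},i})$ on it factors through $\bG(\mathcal B)$, where $\mathcal B=\prod_i\B^+_{\mathrm{dR},i}/\xi_i^k$ \cite[Proposition VI.2.8]{FS}.
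\item[(b)] The map $\pi_\GM\colon\cM_\infty\to\Gr_{\le\mu}$ is a $\bG(\Q_p)$-torsor over an open subspace. It is equivariant for $\widetilde G_b$, which acts on the target through a homomorphism $\widetilde G_b\to\bG(\mathcal B)$.
\item[(c)] The map $\pi_\HT\colon\cM_\infty\to\Gr_{\le\mu^{-1}}$ is a $\bG(\Q_p)$-equivariant $\widetilde G_b$-torsor over the Newton stratum of $b$. If $b$ is basic, this stratum is open and $\widetilde G_b=\underline{\bG_b(\Q_p)}$.
\end{enumerate}
Statements (b) and (c) follow from Beauville--Laszlo gluing and the description of the strata of $\Bun_\bG$ in \cite[Chapter III]{FS}; see \cite[\S4.4]{DRC} for the case of one leg.

\begin{lemma}\label{lem:Gr}
Let $H$ be a compact $p$-adic Lie group with a homomorphism $\underline H\to\bG(\mathcal B)$. Then the action of $H$ on $\Gr_{\le\mu}$ admits flows.
\end{lemma}

\begin{proof}
Put $\xi=\prod_i\xi_i^k$, and let $W$ be the sheaf $\mathbb A_{\inf}/\xi$. Each $\xi_i$ is a non-zero-divisor in $\mathbb A_{\inf}$, and $\mathbb A_{\inf}/\xi_i$ is the disc over $C_i$. So $W$ is a ball of length $km$. There is a natural ring map $W\to\mathcal B$.

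Let $R=A_{\inf}/\xi$. The $\xi_i$ generate distinct maximal ideals of $A_{\inf}[1/p]$, so $\mathcal B(S)$ is the Banach algebra $R[1/p]$. Moreover $\mathcal B(S\times\underline{\Z_p})=C(\Z_p,R[1/p])$. Fix an embedding $\bG\subset\mathrm{GL}_N$. A homomorphism $\rho\colon\Z_p\to H$ then gives a continuous homomorphism to $\mathrm{GL}_N(R[1/p])$. For large $j$ we have $\rho(p^j)\in1+p^2M_N(R)$, and we put $u=\log\rho(p^j)\in p^2M_N(R)$.

The matrix $\exp(wu)\in\mathrm{GL}_N(R\langle w\rangle)$ satisfies the equations of $\bG$ at all $w\in\mathbb N$, hence identically. For $T$ affinoid perfectoid, the ring $\mathbb A_{\inf}(T)/\xi$ is $p$-adically complete, so we can substitute its elements for $w$. This gives a homomorphism of sheaves $W\to\bG(\mathcal B)$, whose restriction to $\underline{\Z_p}$ is $t\mapsto\rho(p^jt)$. Take $w_0=1$.
\end{proof}

\subsection{Independence of locally analytic vectors}

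\begin{theorem}\label{thm:shtukas}
Let $K\subset\bG(\Q_p)$ be a compact open subgroup, and let $H$ be a compact $p$-adic Lie group with a homomorphism $\underline H\to\widetilde G_b$ over $S$. Let $U\subset\cM_\infty$ be a quasi-compact open subspace stable under $K\times H$. Let $\B$ be a period sheaf and put $N=R\Gamma_v(U,\B)$.
\begin{enumerate}
\item The map $N^{R(K\times H)\la}\to N^{RK\la}$ is an equivalence.
\item If $b$ is basic and $H$ is an open subgroup of $\bG_b(\Q_p)$, then $N^{R(K\times H)\la}\to N^{RH\la}$ is an equivalence too.
\end{enumerate}
If $K$ and $H$ are uniform, the estimates of Theorem~\ref{thm:towers}(1) hold for the pair $(K,H)$, and in case (2) also for the pair $(H,K)$.
\end{theorem}

\begin{proof}
By (b), the quotient $X=U/\underline K$ is quasi-compact, and it is separated and \'etale over $\Gr_{\le\mu}$. So it is a spatial diamond. By Lemmas~\ref{lem:Gr} and~\ref{lem:etale}, the action of $H$ on $X$ admits flows. Theorem~\ref{thm:towers}, applied to $U\to X$, gives (1). In case (2), the quotient $U/\underline H$ is separated and \'etale over $\Gr_{\le\mu^{-1}}$ by (c). The same argument then applies with the two groups exchanged.
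\end{proof}

\begin{remark}\label{rem:optimal}
The bound $cr$ cannot be replaced by any function $f(r)=o(r)$. Take a basic local Shimura variety with $\dim\bG>0$, uniform groups $K$ and $H$ as in (2), and a non-empty $U$ with $U/\underline K$ affinoid. Put $V=\hO(U)$. If $V^{K,r}\subset V^{H,f(r)}$ for all $r$, the opposite estimate gives $V^{K,r}\subset V^{K,cf(r)}$. So the spaces $V^{K,r}$ are eventually constant. By \eqref{eq:amice}, there is then an $n$ such that every smooth vector is $K_n$-analytic, hence fixed by $K_n$. This is false, since $U/\underline{K_{n+1}}\to U/\underline{K_n}$ is a finite \'etale map of affinoids of degree $>1$.
\end{remark}

The formal argument used in \cite[\S7.2]{DRC} for the Lubin--Tate tower now applies to every basic datum. For a representation $\Pi$ of $K$, let $\cF_\Pi$ be the associated sheaf on $U/\underline K$.

\begin{corollary}\label{cor:JL}
In the situation of Theorem~\ref{thm:shtukas}(2), let $\Pi$ be an admissible Banach representation of $K$ over $\Q_p$. Then
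\[
R\Gamma_v(U/\underline K,\cF_\Pi)^{RH\la}\simeq R\Gamma_v(U/\underline K,\cF_{\Pi^{K\la}}).
\]
\end{corollary}

\begin{proof}
All tensor products are solid and derived. For solid representations $V$ and $V'$ of $K$, the projection formula and the comparison of group cohomologies \cite[Propositions 2.3.3 and 2.3.4]{DRC} give
\[
R\Gamma(K,V^{RK\la}\otimes V')\simeq R\Gamma(K,V\otimes V'^{\,RK\la}).
\]
Let $N=R\Gamma_v(U,\Q_p)$. Since $H$ acts trivially on $\Pi$, the left side of the corollary is
\[
R\Gamma(K,N^{RH\la}\otimes\Pi)\simeq R\Gamma(K,N^{RK\la}\otimes\Pi)\simeq R\Gamma(K,N\otimes\Pi^{RK\la}).
\]
Finally, $\Pi^{RK\la}=\Pi^{K\la}$ because $\Pi$ is admissible \cite[Proposition 4.48]{RJRC}.
\end{proof}

\subsection{Non-basic local Shimura varieties}
Suppose now that there is one leg $C^\sharp=C_1$ and that $\mu$ is minuscule. Then $\Gr_{\le\mu^{-1}}$ is a flag variety $\Fl$ over $C^\sharp$, and $U/\underline K$ is a rigid space. We let $\hO$ be the period sheaf attached to $C^\sharp$.

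We will use that the basic Newton stratum is open and dense in $\Fl$. Indeed, $[\Fl/\underline{\bG(\Q_p)}]\to\Bun_\bG\times S$ is cohomologically smooth, hence open, by the proof of \cite[Theorem IV.1.19]{FS}. The map $|\Bun_\bG\times S|\to|\Bun_\bG|$ is a bijective quotient map. The basic points form a dense open subset of $|\Bun_\bG|$ \cite[Theorem 6.7]{Vie}.

\begin{theorem}\label{thm:converse}
Let $K$, $H$ and $U$ be as in Theorem~\ref{thm:shtukas}. Suppose that $U$ is non-empty and that $\pi_\HT(U)$ lies in an affine open subset $\Spec A$ of the flag variety. Put $N=R\Gamma_v(U,\hO)$. If $N^{R(K\times H)\la}\to N^{RH\la}$ is an equivalence, then $b$ is basic.
\end{theorem}

\begin{proof}
We may assume that $K$ and $H$ are uniform. For large $n$, let $\mathbb K_n$ be the open affinoid subgroup of $\bG^{\mathrm{ad}}$ attached to $K_n$. We will find a point $u\in U(S)$ and an integer $n$ such that
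\begin{equation}\label{eq:orbit}
\mathbb K_n(C^\sharp)\cdot\pi_\HT(u)\subset\pi_\HT(|U|).
\end{equation}
The orbit map $\mathbb K_n\to\Fl$ is smooth, so the left side contains all classical points of a non-empty open subset of $\Fl$. One of them lies in the basic stratum. By (c), the right side lies in the stratum of $b$. So \eqref{eq:orbit} implies the theorem.

\emph{Step 1: uniformity.} The rigid space $U/\underline K$ has a $C^\sharp$-point. So we can choose the hypercover $T_\bullet\to[U/\underline{K\times H}]$ of \S\ref{ss:derived} such that $\widetilde T_0$ has an $S$-point $u$. We use the same letter for its image in $U$. Consider the cosimplicial Banach algebra
\[
P=\hO(\widetilde T_\bullet/\underline H),\qquad P^k\cong C(K,\hO(T_k)).
\]
It represents $R\Gamma(H,N)=R\Gamma(H,N^{RH\la})$, which is $K$-locally analytic by hypothesis. Let $P_n\subset P$ be the cosimplicial subalgebra of $K_n$-analytic vectors, and let $Q_n$ be the fibre of $P_n\to P$. This is a complex of Banach spaces in degrees $\ge0$, and $\varinjlim_nH^j(Q_n)=0$ for all $j$.

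For given $n$ and $j$, there is an $n'$ such that $H^j(Q_n)\to H^j(Q_{n'})$ is zero. To see this, note that the space of cocycles $Z^j(Q_n)$ is the union over $n'$ of the images of the Banach spaces
\[
\{(z,y)\in Z^j(Q_n)\times Q_{n'}^{j-1}:\ dy=z\}.
\]
By Baire's theorem one of these images is not meagre. By the open mapping theorem it is all of $Z^j(Q_n)$.

\emph{Step 2: Koszul complexes.} Let $z_1,\dots,z_e$ generate the $C^\sharp$-algebra $A$. Since $U$ is quasi-compact, there is an $n_0$ such that $\mathbb K_{n_0}$ maps an affinoid containing $\pi_\HT(U)$ into $(\Spec A)^{\mathrm{ad}}$. The map $\pi_\HT$ is $H$-invariant and $K$-equivariant, so the $z_i$ define elements of $H^0(P_{n_0})$. For $y\in(\Spec A)(C^\sharp)$, let $\Kos_y(-)$ be the Koszul complex of the commuting operators $z_i-z_i(y)$, placed in degrees $[-e,0]$.

For $n\ge n_0$, the group $H^0(\Kos_y(Q_n))$ has a filtration, functorial in $n$, with $e+1$ graded pieces. They are subquotients of finite sums of copies of $H^j(Q_n)$, for $0\le j\le e$. Applying Step 1 a total of $e+1$ times, we find an integer $n\ge n_0$, \emph{independent of $y$}, such that
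\[
H^0(\Kos_y(Q_{n_0}))\longrightarrow H^0(\Kos_y(Q_n))
\]
is zero.

Suppose that $y\notin\pi_\HT(|U|)$. Then the functions $z_i-z_i(y)$ have no common zero on the affinoid perfectoid spaces $\widetilde T_k/\underline H$. So they generate the unit ideal of each $P^k$, and $\Kos_y(P)$ is acyclic. We may therefore replace $Q$ by $P$ in the last display. It follows that the class of $1$ vanishes in $H^0(\Kos_y(P_n))$.

\emph{Step 3: evaluation.} Let $g\in\mathbb K_n(C^\sharp)$ and $y=g\cdot\pi_\HT(u)$. For $f\in P_n^0$, the function $k\mapsto f(ku)$ on $K_n$ is rigid analytic, so it can be evaluated at $g$. This gives a homomorphism of $C^\sharp$-algebras $P_n^0\to C^\sharp$ which sends $z_i$ to $z_i(y)$. Composing it with the projection of $P_n$ onto its term of degree $0$, we get a map of complexes
\[
\Kos_y(P_n)\longrightarrow\Kos_y(C^\sharp).
\]
The target has zero differentials, and $1$ maps to $1$. So the class of $1$ in $H^0(\Kos_y(P_n))$ is not zero. By Step 2 we conclude that $y\in\pi_\HT(|U|)$, which proves \eqref{eq:orbit}.
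\end{proof}

\end{document}
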